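\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ltr}{\mathcal{L}_{\rm tr}}
\newcommand{\Lou}{\mathcal{L}_{\rm OU}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{Fractional power laws for weakly damped Langevin dynamics\\ among periodic obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the effective diffusion coefficient $D_\gamma$ of a Langevin particle reflected by a periodic array of rectangles, as the friction $\gamma$ vanishes. For every size of the rectangles, $D_\gamma$ lies between $\gamma^{-1/15+o(1)}$ and $\gamma^{-1/2+o(1)}$. For rational sizes, $D_\gamma=\gamma^{-\sigma+o(1)}$ with $1/15\le\sigma<1/5$, and $\sigma$ is identified in terms of the second moment of the Kontsevich--Zorich cocycle. The proof applies hypocoercive estimates on surfaces renormalized by the Teichm\"uller flow, one narrow sector of velocities at a time.
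\end{abstract}

\section{Introduction}

A particle which moves through a periodic medium in contact with a heat bath behaves on large scales like a Brownian motion. Its diffusion coefficient determines its mobility, through the Einstein relation, and is a basic quantity in models of surface diffusion. We are interested in how this coefficient depends on the coupling to the bath when the coupling is weak.

The medium considered here is the periodic wind-tree table~\cite{HW,DHL}. Given $a,b\in(0,1)$, let $Q$ be the complement in $\R^2$ of the rectangles $[0,a]\times[0,b]+\Z^2$. With unit mass and temperature, the dynamics is
\begin{equation}\label{eq:Langevin}
dq_t=p_t\,dt,\qquad dp_t=-\gamma p_t\,dt+\sqrt{2\gamma}\,dW_t,
\end{equation}
with specular reflection on $\partial Q$. Here $\gamma>0$ is the friction and $W$ is a planar Brownian motion. The initial position is uniform in a cell and the initial momentum is a standard Gaussian. The diffusion matrix is diagonal by symmetry, so we fix a coordinate vector $e$ and set
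\begin{equation}\label{eq:defD}
D_\gamma=\lim_{t\to\infty}\frac{\mathbb{E}\,|e\cdot(q_t-q_0)|^2}{2t}.
\end{equation}

For a smooth periodic potential in dimension one, Hairer and Pavliotis~\cite{HP} proved that $\gamma D_\gamma$ has a positive limit as $\gamma\to0$. This extends to separable potentials. For non-separable two-dimensional media, simulations have long suggested laws $D_\gamma\approx\gamma^{-\sigma}$ with $\sigma<1$: the value $1/2$ was proposed in~\cite{CBY}, values in $[0,1/3]$ in~\cite{BF}, and values depending on the medium in~\cite{PSV}. The last work points out the lack of theoretical results in this regime. To our knowledge, no periodic medium was known for which a law with $0<\sigma<1$ holds.

Without noise, the wind-tree model is well understood. Delecroix, Hubert and Leli\`evre~\cite{DHL} showed that in almost every direction the displacement grows with exponent $2/3$; see also~\cite{Ba} for an averaged version. Their proof follows Zorich~\cite{Zo} and Forni~\cite{Fo} in renormalizing a fixed direction by the Teichm\"uller flow. It does not apply to~\eqref{eq:Langevin}, where the direction changes at every instant.

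We show that fractional laws do occur for~\eqref{eq:Langevin}. More precisely:
\begin{enumerate}[(1)]
\item for all $a,b$, we prove that $\gamma^{-1/15+o(1)}\le D_\gamma\le\gamma^{-1/2+o(1)}$;
\item for rational $a,b$, we prove that
\[
\lim_{\gamma\to0}\frac{\log D_\gamma}{\log(1/\gamma)}=\frac{\Lambda-1}{5}\in\left[\frac1{15},\frac15\right),
\]
where $\Lambda$ is the growth rate of the mean square Hodge norm of the displacement class;
\item these statements are deduced from bounds on Langevin dynamics on general translation surfaces, which show that the relevant time scale is $\gamma^{-1/5}$.
\end{enumerate}
Our results concern hard obstacles, and we make no claim about smooth potentials.

Several tools are borrowed. Bounding $D_\gamma$ by testing the Poisson equation is done in~\cite{HP}. The local estimate of Lemma~\ref{lem:box} is the kinetic Poincar\'e inequality of~\cite{AAMN} (see also~\cite{CLW}), a variational counterpart of $L^2$ hypocoercivity~\cite{DMS}. Degenerate surfaces are controlled by a negative power of the systole, as in~\cite{EMM,EM,At}. The new ingredients are the renormalization of the kinetic operator, at a scale which depends on the direction, and a kinetic Poincar\'e inequality with a good enough dependence on the systole.

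Section~\ref{sec:setting} describes the unfolded dynamics and its renormalization. The results are stated and discussed in Section~\ref{sec:results}, and all proofs are gathered in Section~\ref{sec:proofs}.

\section{Langevin dynamics on translation surfaces}\label{sec:setting}

We first remove the reflections by unfolding the table (Section~\ref{sec:unfold}). We then express $D_\gamma$ through a Poisson equation (Section~\ref{sec:poisson}), and introduce the geometric quantities which govern it (Section~\ref{sec:renorm}).

\subsection{Unfolding}\label{sec:unfold}

Take the four images of $Q/\Z^2$ under the matrices $\epsilon=\mathrm{diag}(\pm1,\pm1)$ and glue them along the sides of the obstacles. The result is a compact translation surface $M$ with four cone points. On $M$ the dynamics has no reflections:
\begin{equation}\label{eq:unfolded}
dx_t=v_t\,dt,\qquad dv_t=-\gamma v_t\,dt+\sqrt{2\gamma}\,dW_t.
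\end{equation}
We define the solution of~\eqref{eq:Langevin} by folding~\eqref{eq:unfolded} back, with $p=\epsilon v$ on the copy $\epsilon$.

The displacement $e\cdot(q_t-q_0)$ is the integral along $x_t$ of the closed form equal to $(\epsilon e)\cdot dx$ on the copy $\epsilon$. This form has mean zero because $\sum_\epsilon\epsilon=0$. We replace it by a smooth cohomologous form $h$ which vanishes near the cone points. This changes the displacement by a bounded amount.

From now on we work in the following more general setting. The translation surface $M$ is compact and connected, and $\Sigma\subset M$ is a nonempty finite set containing the cone points. The $1$-form $h$ is smooth, closed, not exact, vanishes near $\Sigma$, and satisfies
\begin{equation}\label{eq:zero}
\int_M h_x(w)\,dx=0\qquad\text{for all }w\in\R^2.
\end{equation}
We write $\varphi(x,v)=h_x(v)$, and define $D_\gamma$ by~\eqref{eq:defD} with displacement $\int_0^t\varphi(x_u,v_u)\,du$.

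We call $M$ \emph{square-tiled} if it is a finite cover of a square torus, branched over at most one point. In that case $\Sigma$ is the whole fiber over this point and, after a change of units, the torus is $\R^2/\Z^2$. The wind-tree surface is square-tiled when $a$ and $b$ are rational.

\subsection{The Poisson equation}\label{sec:poisson}

Given the path $(v_t)$, the initial positions whose trajectory meets $\Sigma$ form a countable union of rectifiable curves. On the other points, $x_0\mapsto x_t$ is an injective piecewise translation. Hence~\eqref{eq:unfolded} defines a stationary process $X_t=(x_t,v_t)$ which avoids $\Sigma$. Its law $\mu$ is the product of the normalized area and the standard Gaussian measure $\kappa(v)\,dv$. Its generator on $L^2(\mu)$ is
\[
\cL=\Ltr+\gamma\Lou,\qquad \Ltr=v\cdot\nabla_x,\qquad \Lou=\Delta_v-v\cdot\nabla_v .
\]
By time reversal, the adjoint of $\cL$ is its conjugate under $v\mapsto-v$. In particular, elements of the domain of $\cL$ satisfy the corresponding equation in the sense of distributions away from $\Sigma$.

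\begin{proposition}\label{prop:poisson}
For every $\gamma>0$ there is $\Phi$ in the domain of $\cL$ with $-\cL\Phi=\varphi$. The limit defining $D_\gamma$ exists, and
\begin{equation}\label{eq:D}
D_\gamma=\langle\varphi,\Phi\rangle_{L^2(\mu)}=\gamma\|\nabla_v\Phi\|_{L^2(\mu)}^2 .
\end{equation}
\end{proposition}

\subsection{Renormalization}\label{sec:renorm}

For $g\in\SL_2(\R)$, the surface $gM$ is obtained by composing the charts of $M$ with $g$. It has the same points and the same area measure as $M$, but a different flat metric. Let $\ell(g)$ be the length of the shortest saddle connection of $gM$, that is, of a geodesic segment joining two points of $\Sigma$. Then $\ell$ is bounded above. Let
\[
H(g)=\min\left\{\int|\omega|_{gM}^2\,dx\ :\ \omega=h-dG,\ G\in H^1(M)\right\}
\]
be the squared Hodge norm of the class of $h$. The minimum is attained by the form which is harmonic on $gM$. It follows from the definitions that
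\begin{equation}\label{eq:lip}
\|k\|^{-1}\le\frac{\ell(kg)}{\ell(g)}\le\|k\|,\qquad \|k\|^{-2}\le\frac{H(kg)}{H(g)}\le\|k\|^2\qquad\text{for }k,g\in\SL_2(\R).
\end{equation}

Let $R_\theta$ be the rotation of angle $-\theta$ and $g_s=\mathrm{diag}(e^{-s},e^s)$. In $g_sR_\theta M$, the direction $\theta$ is horizontal and is contracted by the factor $e^{-s}$. For a function $F$ on $\SL_2(\R)$ we set
\[
\cC_sF(g)=\frac1{2\pi}\int_0^{2\pi}F(g_sR_\theta g)\,d\theta,\qquad [F]_s=\cC_sF(\Id).
\]
The second moment exponent of the Kontsevich--Zorich cocycle on the class of $h$ is
\[
\Lambda=\limsup_{s\to\infty}\frac1s\log[H]_s\le2 .
\]

We use two results from Teichm\"uller dynamics. The first is Masur's bound~\cite{Ma}: a given surface has $O(R^2)$ saddle connections of length at most $R$. The second is established in~\cite{DHL}, using~\cite{EKZ,CE}: for the wind-tree surface with any $a,b\in(0,1)$ and either choice of $e$,
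\begin{equation}\label{eq:DHL}
\lim_{s\to\infty}\frac1{2s}\log H(g_sR_\theta)=\frac23\qquad\text{for almost every }\theta .
\end{equation}

\section{The low-friction limit}\label{sec:results}

We begin with bounds at fixed friction (Section~\ref{sec:bounds}), and then turn to exponents (Section~\ref{sec:exponents}).

\subsection{Comparison with the Hodge norm}\label{sec:bounds}

\begin{theorem}\label{thm:bounds}
Let $s_\gamma=\frac15\log(1/\gamma)$. There is $C>0$, depending only on $M$, $\Sigma$ and $h$, such that for all small $\gamma$,
\begin{equation}\label{eq:general}
\frac1C\,e^{-s_\gamma}\,[\ell^2H]_{s_\gamma}\le D_\gamma\le C\gamma^{-1/2}\log(1/\gamma).
\end{equation}
If $M$ is square-tiled, then moreover
\begin{equation}\label{eq:upperST}
D_\gamma\le C\log(1/\gamma)\sum_{0\le k\le s_\gamma+C}e^{-k}\,[H/\ell]_k ,
\end{equation}
the sum being over integers $k$.
\end{theorem}

The scale $e^{s_\gamma}=\gamma^{-1/5}$ has a simple heuristic explanation. In a time $T$, the noise moves the particle sideways by about $\gamma^{1/2}T^{3/2}$. Two parallel trajectories at distance $1/T$ are typically separated by a corner within time $T$. The deterministic itinerary is therefore lost when $\gamma T^5\approx1$. By then the mean square displacement is about $T^\Lambda$, which suggests $D_\gamma\approx T^{\Lambda-1}$.

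The weights $\ell^2$ and $1/\ell$ account for directions close to long periodic channels, in which this picture breaks down. The power $1/\ell$ in~\eqref{eq:upperST} matters: our proof of the next theorem needs a power $\ell^{-\beta}$ with $\beta<\Lambda$.

\subsection{Exponents}\label{sec:exponents}

\begin{theorem}\label{thm:exponent}
Assume that $M$ is square-tiled and that $\Lambda>1$. Then $\frac1s\log[H]_s$ converges to $\Lambda$, and
\[
\lim_{\gamma\to0}\frac{\log D_\gamma}{\log(1/\gamma)}=\frac{\Lambda-1}5 .
\]
If in addition $e^{-2s}H(g_sR_\theta)\to0$ for almost every $\theta$, then $\Lambda<2$.
\end{theorem}

\begin{theorem}\label{thm:windtree}
For the dynamics~\eqref{eq:Langevin} and any $a,b\in(0,1)$,
\[
\frac1{15}\le\liminf_{\gamma\to0}\frac{\log D_\gamma}{\log(1/\gamma)}\le\limsup_{\gamma\to0}\frac{\log D_\gamma}{\log(1/\gamma)}\le\frac12 .
\]
If $a$ and $b$ are rational, the limit exists, equals $(\Lambda-1)/5$, and belongs to $[1/15,1/5)$.
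\end{theorem}

The number $\Lambda$ is a moment exponent, and~\eqref{eq:DHL} only gives $\Lambda\ge4/3$. We do not know a closed formula for it. For irrational parameters we do not prove that the limit exists, and we do not expect the bound $1/2$ to be sharp.

\section{Proofs of the results}\label{sec:proofs}

The constants in $\lesssim$ and $\asymp$ do not depend on $g$ or, except in Section~\ref{sec:proofPoisson}, on $\gamma$. Norms are $L^2$ norms.

We record two elementary facts. First,
\begin{equation}\label{eq:rot}
\|g_sR_\vartheta g_{-s}\|\le1+e^{2s}|\vartheta|\qquad(s\ge0).
\end{equation}
Hence the metrics of $g_sR_\theta M$ and $g_{s'}R_{\theta'}M$ are comparable when $|s-s'|\lesssim1$ and $|\theta-\theta'|\lesssim e^{-2s}$. Second, for $\beta>1$, $s\ge0$ and $w\in\R^2\setminus\{0\}$,
\begin{equation}\label{eq:vector}
\int_0^{2\pi}|g_sR_\theta w|^{-\beta}\,d\theta\lesssim|w|^{-\beta}\int_\R\left(e^{-2s}+e^{2s}\theta^2\right)^{-\beta/2}d\theta\lesssim e^{(\beta-2)s}|w|^{-\beta}.
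\end{equation}
A saddle connection of length at most $1$ in $g_sR_\theta M$ has length at most $e^s$ in $M$. Summing~\eqref{eq:vector} over these saddle connections and using Masur's bound gives
\begin{equation}\label{eq:moments}
[\ell^{-\beta}]_s\lesssim1\quad(1<\beta<2),\qquad[\ell^{-3}]_s\lesssim e^s .
\end{equation}

\subsection{Kinetic Poincar\'e inequalities}

We consider equations of the form
\begin{equation}\label{eq:kin}
(\partial_1+\xi\partial_2)f=\partial_\xi K
\end{equation}
in the sense of distributions, with $f,\partial_\xi f,K\in L^2$. The derivatives $\partial_1,\partial_2$ act on the position, and $\xi$ ranges over an interval. More general right-hand sides are brought to this form by the identity
\begin{equation}\label{eq:absorb}
m(\xi)\,\partial_\xi K+E=\partial_\xi\Big(mK+\int_{\xi_0}^\xi(E-m'K)\Big).
\end{equation}

\begin{lemma}\label{lem:box}
Let $\Omega$ be a square, a disc or a half-disc of diameter $\asymp1$. Let $\cJ$ be an interval of length $\asymp1$ inside a fixed bounded set. If~\eqref{eq:kin} holds on $\Omega\times\cJ$, there is a constant $c$ such that $\|f-c\|\lesssim\|\partial_\xi f\|+\|K\|$.
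\end{lemma}

\begin{proof}
Let $\bar f$ be the average of $f$ in $\xi$, so that $\|f-\bar f\|\lesssim\|\partial_\xi f\|$. Choose $\rho_1,\rho_2\in C_c^\infty(\cJ)$ with
\begin{equation}\label{eq:rho}
\int(1,\xi)\,\rho_1\,d\xi=(1,0),\qquad\int(1,\xi)\,\rho_2\,d\xi=(0,1).
\end{equation}
Testing~\eqref{eq:kin} against $\rho_i$ gives
\[
\partial_i\bar f=-\mathrm{div}\int(1,\xi)\,\rho_i\,(f-\bar f)\,d\xi-\int\rho_i'K\,d\xi .
\]
We conclude by Ne\v{c}as' inequality $\inf_c\|\bar f-c\|\lesssim\|\nabla\bar f\|_{H^{-1}(\Omega)}$, which holds on bounded connected Lipschitz domains~\cite{Ne}.
\end{proof}

\begin{lemma}\label{lem:surface}
Let $M'=gM$ and $\ell=\ell(g)$. Derivatives are taken in the charts of $M'$.
\begin{enumerate}[(a)]
\item For $G\in H^1(M')$ with mean zero, $\|G\|\lesssim\ell^{-1}\|\nabla G\|$.
\item If~\eqref{eq:kin} holds on $(M'\setminus\Sigma)\times(-1,1)$, then $\inf_c\|f-c\|\lesssim\ell^{-2}\|\partial_\xi f\|+\ell^{-1}\|K\|$.
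\item If moreover $M$ is square-tiled, then $\inf_c\|f-c\|\lesssim\|\partial_\xi f\|+\ell^{-1}\|K\|$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of (a) and (b)]
The discs of radius $\ell/2$ around the points of $\Sigma$ are disjoint embedded cones. Cover each of them by half-discs, rotated from one another by $\pi/2$. Add the discs of radius $\ell/8$ centered at a maximal $\ell/16$-separated subset of $\{\mathrm{dist}(\cdot,\Sigma)\ge\ell/4\}$. These discs are embedded, since a closed geodesic shorter than $\ell$ would lie in a cylinder bounded by saddle connections shorter than $\ell$.

We obtain $n\lesssim\ell^{-2}$ Euclidean patches $\Omega_i$ which cover $M'\setminus\Sigma$ with bounded overlap. The graph joining two patches whose intersection has area $\gtrsim\ell^2$ is connected. Given constants $c_i$, put $\varepsilon_i=\|f-c_i\|_{\Omega_i}^2$. For neighboring patches, $\ell^2|c_i-c_k|^2\lesssim\varepsilon_i+\varepsilon_k$. Along a simple path in the graph this gives $\ell^2|c_i-c_1|^2\lesssim n\sum_k\varepsilon_k$. Therefore
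\[
\|f-c_1\|^2\lesssim n^2\sum_k\varepsilon_k\lesssim\ell^{-4}\sum_k\varepsilon_k .
\]
By Lemma~\ref{lem:box} and a dilation, the $c_i$ can be chosen so that $\sum_k\varepsilon_k\lesssim\|\partial_\xi f\|^2+\ell^2\|K\|^2$. This proves (b). For (a), the usual Poincar\'e inequality gives $\sum_k\varepsilon_k\lesssim\ell^2\|\nabla G\|^2$.
\end{proof}

\begin{proof}[Proof of (c)]
Here $\ell$ is the length of a shortest nonzero vector of the lattice $g\Z^2$. Take orthonormal coordinates $(y_1,y_2)$ with $y_1$ along this vector. Then $M'$ is a union of boundedly many cylinders of height $1/\ell$, whose circumferences are bounded integer multiples of $\ell$. They are glued along saddle connections of length exactly $\ell$.

Let $(w_1,w_2)$ be the components of $(1,\xi)$ in these coordinates. Then $|w_1'w_2-w_1w_2'|=1$, and $|w_2|\ge3/4$ on one of the intervals $(3/4,1)$ and $(-1,-3/4)$. By the Poincar\'e inequality in $\xi$, it suffices to bound $f-c$ over that interval. There $\eta=w_1/w_2$ is a regular change of variable onto a bounded interval $\cJ$ of length $\asymp1$. By~\eqref{eq:absorb} we may therefore assume that
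\[
(\partial_{y_2}+\eta\partial_{y_1})f=\partial_\eta K\qquad\text{on }(M'\setminus\Sigma)\times\cJ .
\]
With $B^2=\|\partial_\eta f\|^2+\ell^{-2}\|K\|^2$, we have to show that $\|f-c\|\lesssim B$.

Cut each cylinder into at least two slabs $S$ of equal height $L\asymp\ell^{1/3}$, so that $|S|\asymp\ell^{4/3}$. Cut $\cJ$ into equal intervals $\cJ_k$ of length $\asymp\ell/L$, and pick $\eta_k\in\cJ_k$. Let $\Pi$ be a parallelogram on which $y_2$ varies in an interval of length $\asymp L$ and $y_1-\eta_ky_2$ in an interval of length $\asymp\ell$. Rescaling $y_2$, $y_1-\eta_ky_2$ and $\eta-\eta_k$ by $L$, $\ell$ and $\ell/L$ reduces us to Lemma~\ref{lem:box}. With all norms over $\Pi\times\cJ_k$, we get
\begin{equation}\label{eq:para}
\inf_c\|f-c\|^2\lesssim\frac{\ell^2}{L^2}\|\partial_\eta f\|^2+\frac{L^4}{\ell^2}\|K\|^2\asymp\ell^{4/3}\left(\|\partial_\eta f\|^2+\ell^{-2}\|K\|^2\right).
\end{equation}

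\emph{Inside a slab.} A slab cut along a segment of slope $\eta_k$ is such a parallelogram. Hence there are constants $c_{S,k}$ with
\begin{equation}\label{eq:slab}
\sum_{S,k}\|f-c_{S,k}\|_{S\times\cJ_k}^2\lesssim\ell^{4/3}B^2 .
\end{equation}
Let $f_S(\eta)$ be the average of $f$ over $S$. Then~\eqref{eq:slab} remains true with $f_S$ in place of $f$, and $\sum_S\|f-f_S\|^2_{S\times\cJ}\lesssim B^2$.

\emph{Across a gluing.} Let $S^-$ and $S^+$ be the slabs below and above a gluing segment. For each $k$, the segments of slope $\eta_k$ through it sweep out a parallelogram of height $2L$ which avoids $\Sigma$. This parallelogram meets each of $S^\pm$ in a set of area $\asymp\ell^{4/3}$. Comparing~\eqref{eq:para} on it with~\eqref{eq:slab} gives
\[
\sum_k\ell^{4/3}|\cJ_k|\,|c_{S^+,k}-c_{S^-,k}|^2\lesssim\ell^{4/3}B^2,\qquad\text{hence}\qquad\int_\cJ|f_{S^+}-f_{S^-}|^2\,d\eta\lesssim B^2 .
\]
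Fix $\rho\in C_c^\infty(\cJ)$ with integral $1$, and put $m_S=\int\rho f_S\,d\eta$. Then $|m_{S^+}-m_{S^-}|\lesssim B$.

\emph{Along a cylinder.} Let $F(y_2)$ be the average over $y_1$ of $\int\rho f\,d\eta$. By the equation, $F'$ is the average over $y_1$ of $-\int\rho'K\,d\eta$. The circumference is at least $\ell$ and the area is bounded, so the oscillation of $F$ is $\lesssim\ell^{-1}\|K\|\le B$. Each $m_S$ is an average of $F$.

Since $M'$ is connected and has boundedly many cylinders, there is a constant $c$ with $|m_S-c|\lesssim B$ for all $S$. Finally, $\sum_S\|f_S-m_S\|^2_{S\times\cJ}\lesssim\|\partial_\eta f\|^2$. Adding these estimates gives $\|f-c\|\lesssim B$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:poisson}}\label{sec:proofPoisson}

Let $\psi$ be in the domain of $\cL$ and smooth away from $\Sigma$. Then
\[
N_t=\psi(X_t)-\psi(X_0)-\int_0^t\cL\psi(X_u)\,du
\]
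is a square integrable martingale with stationary increments. Thus $\mathbb{E}N_t^2/t$ is constant, and letting $t\to0$ shows that it equals $-2\langle\psi,\cL\psi\rangle$. Since the process avoids $\Sigma$, It\^o's formula gives $dN_t=\sqrt{2\gamma}\,\nabla_v\psi(X_t)\cdot dW_t$. Therefore
\begin{equation}\label{eq:energy}
-\langle\psi,\cL\psi\rangle=\gamma\|\nabla_v\psi\|^2=\frac{\mathbb{E}N_t^2}{2t}.
\end{equation}

For $\lambda>0$ let $\Phi_\lambda=(\lambda-\cL)^{-1}\varphi$. It has mean zero, it is smooth away from $\Sigma$ by H\"ormander's theorem, and $\lambda\|\Phi_\lambda\|\le\|\varphi\|$. The Gaussian average of $\varphi$ vanishes at every $x$. So~\eqref{eq:energy} and the Gaussian Poincar\'e inequality give $\gamma\|\nabla_v\Phi_\lambda\|\le\|\varphi\|$.

Fix $\chi\in C_c^\infty(1,2)$ with $\int r\chi(r)\,dr=1$, and set $f(x,\xi)=\int\Phi_\lambda(x,r,r\xi)\,r\chi(r)\,dr$. Integrate the equation $\Ltr\Phi_\lambda=\lambda\Phi_\lambda-\varphi-\gamma\Lou\Phi_\lambda$ against $\chi(r)$ and use~\eqref{eq:absorb}. This gives~\eqref{eq:kin}, with $\|K\|$ and $\|\partial_\xi f\|$ bounded uniformly in $\lambda$. By Lemma~\ref{lem:surface}(b), $f$ is at bounded distance from a constant. Both $f$ and $\Phi_\lambda$ are within $C\|\nabla_v\Phi_\lambda\|$ of the Gaussian average of $\Phi_\lambda$. As $\Phi_\lambda$ has mean zero, it is bounded in $L^2(\mu)$.

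Since $\cL$ is closed, a weak limit point $\Phi$ as $\lambda\to0$ lies in its domain and solves $-\cL\Phi=\varphi$. It is smooth away from $\Sigma$. With $\psi=\Phi$, the displacement equals $N_t+\Phi(X_0)-\Phi(X_t)$, and~\eqref{eq:D} follows from~\eqref{eq:energy}.\qed

\subsection{Proof of the lower bound in Theorem~\ref{thm:bounds}}

We first represent the Hodge norm by a regular flux.

\begin{lemma}\label{lem:flux}
On $gM$ there is a smooth divergence-free vector field $Z$, vanishing near $\Sigma$, such that
\[
\int h(Z)\,dx=H(g),\qquad\|Z\|^2\lesssim H(g),\qquad\|\nabla Z\|^2\lesssim\ell(g)^{-2}H(g).
\]
\end{lemma}

\begin{proof}
Let $\omega$ be the harmonic form in the class of $h$. The dual vector field $Z_0$ is divergence-free. On the disc of radius $\ell/2$ around a point of $\Sigma$, write $Z_0=\nabla^\perp\psi$, with $\psi$ harmonic and of mean zero. Let $\chi$ be a cutoff at scale $\ell$, equal to $1$ up to radius $\ell/8$ and to $0$ beyond $\ell/4$. Define $Z$ by subtracting $\nabla^\perp(\chi\psi)$ from $Z_0$ in each disc.

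Since $Z$ is divergence-free and $\omega$ is closed, $\int h(Z)=\int\omega(Z)=\int\omega(Z_0)=H(g)$. The Poincar\'e inequality on the discs bounds $\|Z\|$. Interior estimates for harmonic functions, at distance $\gtrsim\ell$ from $\Sigma$, bound $\|\nabla Z\|$.
\end{proof}

Let $T=\gamma^{-1/5}$ and $\delta=T^{-2}$. Choose equally spaced angles $\theta_j$, with spacing between $4\delta$ and $8\delta$. Let $H_j$, $\ell_j$ and $Z_j=(Z_j^1,Z_j^2)$ be associated with $M_j=g_{s_\gamma}R_{\theta_j}M$.

For a given $j$, write $(v_1,v_2)=R_{\theta_j}v$ and $\xi=v_2/\delta$. In the charts of $M_j$, the velocity is $T^{-1}(v_1,\xi)$. Take $\chi\in C_c^\infty(1,2)$ with integral $1$ and $\rho_1,\rho_2\in C_c^\infty(-1,1)$ satisfying~\eqref{eq:rho}. Define $f_j$ by
\[
\kappa(v)f_j(x,v)=\chi(v_1)\left(v_1^{-1}\rho_1(\xi)Z_j^1(x)+\rho_2(\xi)Z_j^2(x)\right).
\]
These functions have disjoint supports in $v$, of area $\lesssim\delta$, on which $\kappa\asymp1$. They are chosen so that
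\[
\int T^{-1}(v_1,\xi)\,\kappa f_j\,dv_2=T^{-3}\chi(v_1)Z_j .
\]
Consequently $\langle\varphi,f_j\rangle\asymp T^{-3}H_j$. Since $Z_j$ is divergence-free, we also have $\int\kappa\,\Ltr f_j\,dv_2=0$. Thus $\kappa\,\Ltr f_j=\partial_{v_2}\Psi_j$, where $\Psi_j$ is supported in $\{1<v_1<2,\ |v_2|<\delta\}$ and $|\Psi_j|\lesssim\delta T^{-1}|\nabla Z_j|$. By Lemma~\ref{lem:flux},
\[
\gamma\|\nabla_vf_j\|^2\lesssim\gamma\delta^{-1}H_j=T^{-3}H_j,\qquad
\gamma^{-1}\|\Psi_j\|^2\lesssim\gamma^{-1}\delta^3T^{-2}\ell_j^{-2}H_j=T^{-3}\ell_j^{-2}H_j .
\]

Test the Poisson equation against $f=\sum_j\ell_j^2f_j$, and put $\cS=T^{-3}\sum_j\ell_j^2H_j$. Integrating by parts in $v_2$ and using~\eqref{eq:D}, we find
\[
\cS\asymp\langle\varphi,f\rangle=\gamma\langle\nabla_v\Phi,\nabla_vf\rangle+\langle\Phi,\Ltr f\rangle
\lesssim D_\gamma^{1/2}\Big(\sum_j\ell_j^4\left(\gamma\|\nabla_vf_j\|^2+\gamma^{-1}\|\Psi_j\|^2\right)\Big)^{1/2}\lesssim(D_\gamma\cS)^{1/2}.
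\]
Hence $D_\gamma\gtrsim\cS$. By~\eqref{eq:lip} and~\eqref{eq:rot}, $\cS\asymp T^{-1}[\ell^2H]_{s_\gamma}$.\qed

\subsection{Proof of the upper bounds in Theorem~\ref{thm:bounds}}

\paragraph{Reduction to directions.}
Let $\Phi^+$ and $\Phi^-$ be the even and odd parts of $\Phi$ in $v$. Since $\varphi$ is odd,
\[
D_\gamma=\langle\varphi,\Phi^-\rangle,\qquad\Ltr\Phi^-+\gamma\Lou\Phi^+=0 .
\]
Write $v=re_\theta$ with $e_\theta=(\cos\theta,\sin\theta)$. Let $\nu(dr)=re^{-r^2/2}dr$, $r_0=\gamma^{1/6}$ and $\chi(r)=\min(1,r/r_0)$. Define on $M\times\mathbb{S}^1$
\[
f=\int r\chi\,\Phi^-\,d\nu,\qquad K=-\gamma\int r^{-2}\chi\,\partial_\theta\Phi^+\,d\nu,\qquad E=\gamma\int\chi'\,\partial_r\Phi^+\,d\nu .
\]
Integrals over $M\times\mathbb{S}^1$ are taken with respect to the uniform probability measure. Testing the equation for $\Phi^-$ against functions $\chi(r)G(x,\theta)$ gives
\begin{equation}\label{eq:circle}
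e_\theta\cdot\nabla_xf=\partial_\theta K+E .
\end{equation}
We have $\int r^{-2}\chi^2\,d\nu\lesssim\log(1/\gamma)$ and $\int\chi'^2\,d\nu\lesssim1$. So the Cauchy--Schwarz inequality and~\eqref{eq:D} yield
\begin{equation}\label{eq:cost}
\cE:=\gamma\|\partial_\theta f\|^2+\gamma^{-1}\left(\|K\|^2+\|E\|^2\right)\lesssim D_\gamma\log(1/\gamma).
\end{equation}
Moreover $\varphi=-r\,\partial_\theta^2\,h(e_\theta)$. One integration by parts in $\theta$ gives $|\langle(1-\chi)\varphi,\Phi\rangle|\lesssim r_0^3\|\nabla_v\Phi\|=D_\gamma^{1/2}$. Hence
\begin{equation}\label{eq:pairing}
D_\gamma\le\int h(e_\theta)f+CD_\gamma^{1/2}.
\end{equation}

\paragraph{Choice of scales.}
Let $m=1$ for the proof of~\eqref{eq:upperST}, and $m=-1$ for the proof of the upper bound in~\eqref{eq:general}. In both cases Lemma~\ref{lem:surface} reads
\begin{equation}\label{eq:both}
\inf_c\|f-c\|^2\lesssim\ell^{2m-2}\|\partial_\xi f\|^2+\ell^{-2}\|K\|^2
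\end{equation}
for solutions of~\eqref{eq:kin}. We balance the two terms by defining $s(\theta)$ through
\[
\gamma e^{5s}=\ell(g_sR_\theta)^m .
\]
The function $s\mapsto\log\ell(g_sR_\theta)$ is $1$-Lipschitz, so the solution is unique. Since $e^{-s}\lesssim\ell(g_sR_\theta)\lesssim1$, it tends to infinity as $\gamma\to0$, uniformly in $\theta$, and
\begin{equation}\label{eq:smax}
s(\theta)\le s_\gamma+C\quad(m=1),\qquad s(\theta)\le\tfrac14\log(1/\gamma)+C\quad(m=-1).
\end{equation}

By~\eqref{eq:rot}, $|s(\theta')-s(\theta)|\le1$ whenever $|\theta'-\theta|\le e^{-2s(\theta)}$. The length scale $e^{-2s(\theta)}$ is thus slowly varying, and a Whitney covering applies. It gives angles $\theta_j$ such that, with $T_j=e^{s(\theta_j)}$ and $\delta_j=T_j^{-2}$, the arcs $\cI_j=\{|\theta-\theta_j|<\arctan\delta_j\}$ have bounded overlap. It also gives a partition of unity $\psi_j\in C_c^\infty(\cI_j)$ with $|\psi_j'|\lesssim\delta_j^{-1}$.

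Let $M_j=g_{s(\theta_j)}R_{\theta_j}M$, with associated quantities $H_j$ and $\ell_j$. Then $\gamma=\ell_j^mT_j^{-5}$. When $\cI_j$ and $\cI_k$ meet, $T_j\asymp T_k$ and the metrics of $M_j$ and $M_k$ are comparable. We set
\[
\cS=\sum_j\delta_jT_j^{-1}H_j\ell_j^{m-2}.
\]

Let $\omega_j=h-dG_j$ be the harmonic form on $M_j$, with $G_j$ of mean zero. With $G(x,\theta)=\sum_j\psi_j(\theta)G_j(x)$, we have
\begin{equation}\label{eq:split}
h(e_\theta)=e_\theta\cdot\nabla_xG+\sum_j\psi_j(\theta)\,\omega_j(e_\theta).
\end{equation}
We pair each of the two terms with $f$.

\paragraph{The exact term.}
If $\cI_j$ meets $\cI_k$, Lemma~\ref{lem:surface}(a) on $M_j$ gives
\[
\|G_j-G_k\|^2\lesssim\ell_j^{-2}\|\omega_j-\omega_k\|_{M_j}^2\lesssim\ell_j^{-2}H_j .
\]
The same lemma on $M$ gives $\|G_j\|^2\lesssim\|h\|_M^2+\|\omega_j\|_M^2\lesssim T_j^2H_j$, where we used $0<H(\Id)\le T_j^2H_j$. On $\cI_k$ we have $\partial_\theta G=\sum_j\psi_j'(G_j-G_k)$. Therefore
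\[
\gamma\left(\|\partial_\theta G\|^2+\|G\|^2\right)\lesssim\gamma\sum_j\delta_jT_j^4\ell_j^{-2}H_j=\cS .
\]
Points have zero capacity in dimension two, so $C_c^\infty(M\setminus\Sigma)$ is dense in $H^1(M)$. We may thus test~\eqref{eq:circle} against $G$, which gives
\[
\left|\int(e_\theta\cdot\nabla_xG)f\right|=\left|\int(K\partial_\theta G-EG)\right|\lesssim(\cS\cE)^{1/2}.
\]

\paragraph{The harmonic terms.}
On $\cI_j$ use the variable $\xi=T_j^2\tan(\theta-\theta_j)\in(-1,1)$. In the charts of $M_j$,
\[
e_\theta=T_j^{-1}\cos(\theta-\theta_j)\,(1,\xi).
\]
By~\eqref{eq:absorb}, equation~\eqref{eq:circle} takes the form~\eqref{eq:kin} on $M_j$, with a flux of norm $\lesssim T_j^3(\|K\|+\|E\|)$. Let $\cE_j$ be the part of $\cE$ coming from $M\times\cI_j$. By~\eqref{eq:both} there is a constant $c_j$ with
\[
\|f-c_j\|_{M\times\cI_j}^2\lesssim\left(\ell_j^{2m-2}T_j^{-4}\gamma^{-1}+\ell_j^{-2}T_j^6\gamma\right)\cE_j=2T_j\ell_j^{m-2}\cE_j .
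\]
On the other hand $\|\omega_j(e_\theta)\|_{M\times\cI_j}^2\lesssim\delta_jT_j^{-2}H_j$, and $\int_M\omega_j(e_\theta)\,dx=0$ by~\eqref{eq:zero}. Hence
\[
\Big|\sum_j\int\psi_j\,\omega_j(e_\theta)f\Big|=\Big|\sum_j\int\psi_j\,\omega_j(e_\theta)(f-c_j)\Big|
\lesssim\sum_j\left(\delta_jT_j^{-1}H_j\ell_j^{m-2}\cE_j\right)^{1/2}\lesssim(\cS\cE)^{1/2}.
\]

\paragraph{Conclusion.}
Together with~\eqref{eq:cost}, \eqref{eq:pairing} and~\eqref{eq:split}, these bounds give $D_\gamma\lesssim1+\cS\log(1/\gamma)$. Grouping the angles according to the integer part of $s(\theta)$,
\[
\cS\lesssim\int e^{-s(\theta)}\,(H\ell^{m-2})(g_{s(\theta)}R_\theta)\,d\theta\lesssim\sum_{0\le k\le\max s}e^{-k}\,[H\ell^{m-2}]_k .
\]
For $m=1$ this is~\eqref{eq:upperST}, by~\eqref{eq:smax}; the additive constant is absorbed by the term $k=0$. For $m=-1$, we use $H(g_kR_\theta)\lesssim e^{2k}$ and~\eqref{eq:moments}. The $k$-th term is then $\lesssim e^{2k}$, so that $\cS\lesssim\gamma^{-1/2}$ by~\eqref{eq:smax}.\qed

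\subsection{Proof of Theorem~\ref{thm:exponent}}

We have to show that the weights in Theorem~\ref{thm:bounds} do not affect the growth rate, and that this rate is a limit. Fix $1<\beta<\beta'<\Lambda$.

There are finitely many covers of the punctured torus of a given degree. Hence a finite index subgroup $\Gamma\subset\SL_2(\Z)$ lifts to a group of affine automorphisms of $M$ preserving $\Sigma$. Let $\cV\subset H^1(M;\R)$ be the span of the images of the class of $h$ under these automorphisms. For nonzero $h'\in\cV$, let $H_{h'}$ be its squared Hodge norm, and put $F_{h'}=H_{h'}\ell^{-\beta}$. By~\eqref{eq:lip}, each $F=F_{h'}$ is invariant under rotations on the left and satisfies $F(kg)\le\|k\|^4F(g)$.

\paragraph{Three properties of circle averages.}
First, the Cartan decomposition shows that $\cC_s\cC_{s'}F$ is the average over $\vartheta$ of $\cC_{\rho(\vartheta)}F$, where
\[
e^{\rho(\vartheta)}=\|g_{s'}R_\vartheta g_s\|\in\left[e^{s+s'}|\cos\vartheta|,\ e^{s+s'}\right].
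\]
Keeping only $|\vartheta|\le1$, we obtain
\begin{equation}\label{eq:sub}
\cC_{s+s'}F\le C_0\,\cC_s\cC_{s'}F
\end{equation}
with an absolute constant $C_0$.

Second, for $k$ in a bounded set,
\begin{equation}\label{eq:base}
\cC_sF(kg)\asymp\cC_sF(g).
\end{equation}
Indeed $R_\theta k=b_\theta R_{\vartheta(\theta)}$, where $b_\theta$ is upper triangular and bounded, and $\vartheta$ is a diffeomorphism of the circle with $|\vartheta'|\asymp1$. The matrices $g_sb_\theta g_{-s}$ remain bounded for $s\ge0$.

Third, suppose that $\ell(g)\le e^{-\tau}$, and let $w$ be a shortest vector of $g\Z^2$. The lattice vectors not parallel to $w$ have length at least $e^\tau$. Hence $g_\tau R_\theta w$ is a shortest vector of $g_\tau R_\theta g\Z^2$ for every $\theta$. By~\eqref{eq:lip} and~\eqref{eq:vector}, $\cC_\tau F(g)\le Ce^{2\tau}e^{(\beta-2)\tau}F(g)$, with $C$ independent of $\tau$. We fix $\tau$ so large that
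\begin{equation}\label{eq:cusp}
C_0\,\cC_\tau F(g)\le e^{\beta'\tau}F(g)\qquad\text{whenever }\ell(g)\le e^{-\tau}.
\end{equation}

\paragraph{A submultiplicative quantity.}
Define
\[
A(s)=\sup_{g,\ h'\in\cV\setminus\{0\}}\frac{\cC_sF_{h'}(g)}{F_{h'}(g)},\qquad U(s)=[F_h]_s,\qquad I(s)=[\ell^2H]_s .
\]
Then $e^{-4s}\le A(s)\le e^{4s}$, and
\begin{equation}\label{eq:chain}
I(s)\lesssim[H]_s\lesssim[H/\ell]_s\lesssim U(s)\lesssim A(s).
\end{equation}
By~\eqref{eq:sub}, $A(s+s')\le C_0A(s)A(s')$. Fekete's lemma shows that $\Lambda'=\lim\frac1s\log A(s)$ exists and that $A(s)\ge C_0^{-1}e^{\Lambda's}$. By~\eqref{eq:chain}, $\Lambda'\ge\Lambda>\beta'$.

If $\ell(g)>e^{-\tau}$, then $g=kg_0$ with $k$ in a fixed compact set and $g_0\in\Gamma$. Right multiplication by $g_0$ preserves $\ell$, and replaces $h'$ by another element $h''$ of $\cV$. Take a basis $(h_i)$ of $\cV$ made of images of $h$, so that $F_{h_i}(\cdot)=F_h(\cdot\,k_i)$ for some $k_i\in\Gamma$. Using~\eqref{eq:base} twice,
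\[
\frac{\cC_sF_{h'}(g)}{F_{h'}(g)}\lesssim\frac{[F_{h''}]_s}{H_{h''}(\Id)}\lesssim\sum_i\cC_sF_h(k_i)\lesssim U(s).
\]
If instead $\ell(g)\le e^{-\tau}$, then~\eqref{eq:sub} and~\eqref{eq:cusp} give
\[
\cC_{s+\tau}F(g)\le C_0A(s)\,\cC_\tau F(g)\le e^{\beta'\tau}A(s)F(g).
\]
Thus $A(s+\tau)\le\max\{e^{\beta'\tau}A(s),\,CU(s+\tau)\}$. Iterating, we obtain
\begin{equation}\label{eq:AU}
e^{\Lambda's}\lesssim A(s)\lesssim\max_{0\le s'\le s}e^{\beta'(s-s')}U(s').
\end{equation}

\paragraph{Removing the weights.}
Where $\ell>e^{-\tau}$ we have $\cC_\tau F_h\lesssim\ell^2H$. With~\eqref{eq:sub} and~\eqref{eq:cusp}, this gives $U(s+\tau)\le e^{\beta'\tau}U(s)+CI(s)$. Iterating and inserting the result in~\eqref{eq:AU},
\[
e^{\Lambda's}\lesssim(1+s)\max_{0\le s'\le s}e^{\beta'(s-s')}I(s').
\]
By~\eqref{eq:chain}, $I(s')\le e^{\Lambda's'+o(s)}$ uniformly for $s'\le s$. Since $\beta'<\Lambda'$, the maximum must be attained at some $s'=s-o(s)$, and there $I(s')\ge e^{\Lambda's-o(s)}$. The function $\log I$ is Lipschitz by~\eqref{eq:lip}, so $I(s)\ge e^{\Lambda's-o(s)}$.

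All the quantities in~\eqref{eq:chain} are therefore equal to $e^{\Lambda's+o(s)}$, and $\Lambda'=\Lambda$. As $\Lambda>1$, both the lower bound in~\eqref{eq:general} and the upper bound~\eqref{eq:upperST} equal $e^{(\Lambda-1+o(1))s_\gamma}$. This proves the formula for the exponent.

Finally, assume that $e^{-2s}H(g_sR_\theta)\to0$ for almost every $\theta$. These functions of $\theta$ are uniformly bounded. By~\eqref{eq:moments} with an exponent in $(\beta,2)$, the functions $\ell(g_sR_\theta)^{-\beta}$ are uniformly integrable. Hence $U(s)=o(e^{2s})$. Since $\beta'<2$, the right-hand side of~\eqref{eq:AU} is $o(e^{2s})$, which forces $\Lambda<2$.\qed

\subsection{Proof of Theorem~\ref{thm:windtree}}

The bound $1/2$ follows from~\eqref{eq:general}. By~\eqref{eq:moments} and Markov's inequality, there is $\ell_0>0$ such that, for every $s$, we have $\ell(g_sR_\theta)\ge\ell_0$ for a proportion at least $3/4$ of the angles. Let $\varepsilon>0$. By~\eqref{eq:DHL}, for large $s$ we have $H(g_sR_\theta)\ge e^{(4/3-\varepsilon)s}$ for a proportion at least $3/4$ of the angles. Hence
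\[
[\ell^2H]_s\ge\tfrac12\,\ell_0^2\,e^{(4/3-\varepsilon)s}.
\]
The lower bound in~\eqref{eq:general} then gives $D_\gamma\gtrsim\gamma^{-(1/3-\varepsilon)/5}$, which is the bound $1/15$. The same estimate shows that $\Lambda\ge4/3$.

If $a$ and $b$ are rational, the surface is square-tiled and Theorem~\ref{thm:exponent} applies. Its last assumption holds by~\eqref{eq:DHL}. So the limit exists and equals $(\Lambda-1)/5$, with $4/3\le\Lambda<2$.\qed

\end{document}
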